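\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}

\begin{document}

\title{Upper Bounds on Envelopes of Large-Degree Polynomials\\ via Partitions of Jet Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The lower envelope of $n$ real polynomials of degree $s$ is described by an order-$s$ Davenport-Schinzel sequence, so it has at most $\lambda(s,n)$ pieces. When $s$ is \emph{fixed} this bound is nearly linear in $n$. When $s\ge n^{\delta}$, for any constant $\delta>0$, Wellman and Pettie proved that $\lambda(s,n)=\Theta(n^2s)$.

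We show that polynomials cannot realize this quadratic growth for small $\delta$. For every $\eps>0$ there is a $C$ such that the envelope has at most $s^Cn^{1+\eps}$ pieces, for all $n$ and all $s\ge2$. It follows that the maximum number of pieces is $n^{1+o(1)}$ if and only if $s=n^{o(1)}$.

The bound comes from a cutting theorem. The graphs of the polynomials can be cut into $s^Cn^{1+\eps}$ arcs, any two of which meet $O(\eps^{-6})$ times, \emph{whatever the degree}.
\end{abstract}

\section{Introduction}

Davenport and Schinzel~\cite{DS65} arrived at their sequences through a question in analysis. Given $n$ solutions of a linear differential equation with constant coefficients, how often can the identity of the extreme one change? The basic case is $y^{(s+1)}=0$, whose solutions are the polynomials of degree at most $s$. For distinct real polynomials $f_1,\ldots,f_n$, a \emph{piece} of the lower envelope $\min_a f_a$ is a maximal interval of positive length on which it agrees with one $f_a$. Define
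\[
E(s,n)=\text{the maximum number of pieces, over all $f_1,\ldots,f_n$ of degree at most $s$.}
\]
Let $\lambda(s,n)$ be the maximum length of a sequence over $n$ symbols with no two equal adjacent terms and no subsequence $abab\cdots$ of length $s+2$. Two of the polynomials cross at most $s$ times, and therefore
\begin{equation}\label{eqn:trivial}
E(s,n)\le\lambda(s,n)\le\binom n2 s+1.
\end{equation}
The first inequality forgets everything about polynomials except their crossing numbers. We ask how much it loses when $s$ grows with $n$.

\subsection{Polynomials of Fixed Degree}

For fixed $s$ it loses very little. The work of Hart and Sharir~\cite{HS86}, Agarwal, Sharir, and Shor~\cite{ASS89}, Nivasch~\cite{Nivasch10}, and Pettie~\cite{Pettie15} determines $\lambda(s,n)$ almost exactly in terms of the inverse-Ackermann function. We need only a weak consequence.

\begin{theorem}[see \cite{ASS89,Nivasch10,Pettie15}]\label{thm:fixed}
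For each fixed $m$, $\lambda(m,N)=O(N\log N)$.
\end{theorem}

Another line of work lowers crossing numbers by \emph{cutting} curves. Tamaki and Tokuyama~\cite{TT98} cut pseudo-parabolas into pseudo-segments, that is, arcs that pairwise meet at most once. Chan~\cite{Chan03} extended this to graphs of polynomials. Sharir and Zahl~\cite{SZ17}, building on Aronov and Sharir~\cite{AS18}, proved that $n^{3/2}\log^{O(1)}n$ cuts turn $n$ algebraic curves of fixed degree into pseudo-segments.

\subsection{Polynomials of Large Degree}

The published upper bounds on $\lambda(s,n)/n$ are at least exponential in $s$. Once $s$ is a large multiple of $\log n$ they are no better than (\ref{eqn:trivial}). Roselle and Stanton~\cite{RS71} showed that the second inequality in (\ref{eqn:trivial}) has the right order of magnitude when $s\ge n$, and Wellman and Pettie showed that this begins much earlier.

\begin{theorem}[Wellman and Pettie~\cite{WP18}]\label{thm:WP}
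For each fixed $\delta>0$, if $s\ge n^\delta$ then $\lambda(s,n)=\Theta(n^2s)$.
\end{theorem}

Geneson~\cite{Geneson26} recently found the leading constant when $s/\sqrt n\to\infty$. So in this range no argument based on crossing numbers alone can give a subquadratic bound on $E(s,n)$. The constructions, however, produce sequences and not polynomials.

\subsection{Summary and New Results}

We prove that for every $\eps>0$ there are constants $C$ and $m=O(\eps^{-6})$ with the following properties, for all $n$ and all $s\ge2$.
\begin{itemize}
\item The graphs of any $n$ distinct polynomials of degree at most $s$ can be cut into at most $s^Cn^{1+\eps}$ arcs, any two of which meet at most $m$ times. To our knowledge this is new even for fixed $s>m$.
\item $n\floor{s/2}\le E(s,n)\le s^Cn^{1+\eps}$. Hence $E(s,n)=n^{1+o(1)}$ exactly when $s=n^{o(1)}$.
\item If $s=\ceil{n^\delta}$ and $\delta>0$ is small enough in terms of $\eps$, then $E(s,n)=O(n^{1+\eps})$, whereas $\lambda(s,n)=\Theta(n^{2+\delta})$. The Davenport-Schinzel bound is then too large by almost a factor of $n$.
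\end{itemize}
No assumption is made on the size of the coefficients. The exponent $C$ is exponential in $1/\eps$, so our upper bound says nothing when $s$ is comparable to $n$.

The proof lifts each polynomial $f$ to its \emph{jet curve} $(f,f',\ldots,f^{(D-1)})$ in $\R^D$ and applies the polynomial partitioning of Guth and Katz~\cite{GK15}. Lifting by derivatives has been used to count tangencies by Ellenberg, Solymosi, and Zahl~\cite{ESZ16}, and for cutting in~\cite{SZ17}. Zahl~\cite{Zahl23} combined higher jets with partitioning to count approximate tangencies of high order at a given scale, with a loss that depends on the scale. Here we must handle all scales at once, at a cost polynomial in the degree.

The new step is Theorem~\ref{thm:separation}. It says that, after a few cuts, two polynomials whose jet curves lie in different cells meet only a bounded number of times. We show that their difference nearly solves a linear differential equation of bounded order. On the real line this would prove nothing, because polynomials can imitate $\cos\omega x$. On a suitable complex circle it forces the difference to have only a few significant terms. Two of our tools are borrowed. The tower of projections in Section~\ref{sect:linearize} is in the style of Collins~\cite{Collins75}, and the idea of working with discs and annuli on which algebraic functions behave like monomials is that of Binyamini and Novikov~\cite{BN19}.

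\subsection{Overview of the Paper}

Section~\ref{sect:warmup} gives the lower bound and reduces the upper bounds to counting \emph{lenses}. Section~\ref{sect:ode} bounds the number of real roots of a polynomial that nearly solves a differential equation. Section~\ref{sect:linearize} extracts such equations from a hypersurface that separates two jet curves. Section~\ref{sect:separation} chooses the cuts and Section~\ref{sect:counting} counts the lenses. Open problems are collected in Section~\ref{sect:conclusion}.

\section{A Simple Construction and a Reduction}\label{sect:warmup}

Let $n\ge2$, $\sigma=\floor{s/2}\ge1$, and $f_a(x)=\re\big(e^{2\pi ia/n}(1+ix)^{2\sigma}\big)$ for $1\le a\le n$. As $x$ runs over $\R$, the argument of $(1+ix)^{2\sigma}$ increases by $2\pi\sigma$. The smallest $f_a$ changes each time the argument advances by $2\pi/n$. This proves the lower bound.

\begin{theorem}\label{thm:lower}
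For $n,s\ge2$, $E(s,n)\ge n\floor{s/2}$.
\end{theorem}

\begin{definition}
Let $f_1,\ldots,f_n$ be real polynomials of degree at most $s$, not necessarily distinct. An \emph{$m$-lens} is a triple $(a,b,I)$ where $I$ is a compact interval containing at least $m$ points at which $f_a-f_b$ changes sign. Two lenses \emph{overlap} if they share an index and their intervals intersect. Let $T_m(s,n)$ be the maximum size of a set of pairwise non-overlapping $m$-lenses, over all choices of $f_1,\ldots,f_n$.
\end{definition}

In such a set each index occurs in at most $ns$ lenses, so $T_m(s,n)$ is finite.

\begin{lemma}\label{lem:reduction}
The graphs of $n$ distinct polynomials of degree at most $s$ can be cut into at most $N=n+2T_m(s,n)$ closed arcs, any two of which meet at most $m$ times. Moreover, $E(s,n)\le\lambda(m+2,N)$.
\end{lemma}

\begin{proof}
Consider the finitely many $m$-lenses of the \emph{derivatives} $f_1',\ldots,f_n'$ whose intervals are spanned by $m$ consecutive sign changes. Call $(a,b,I)$ \emph{hit} if $f_a$ or $f_b$ has been cut at a point of $I$. Repeatedly take a lens that is not hit and whose right endpoint is leftmost, and cut both of its polynomials at that endpoint. The lenses taken do not overlap, so there are at most $2T_m(s,n)$ cuts. If arcs of $f_a$ and $f_b$ met $m+1$ times, then $f_a'-f_b'$ would change sign $m$ times in the interior of their common domain, and some lens would not be hit.

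In each piece of the envelope choose a point that is not a cut and at which the minimum is strict. List the arcs that attain the minimum at these points. Adjacent terms differ. If two arcs alternate at $x_1<\cdots<x_k$, then both are defined on $[x_2,x_{k-1}]$ and meet at least $k-3$ times there. Thus $k\le m+3$.
\end{proof}

\section{Approximate Solutions of Differential Equations}\label{sect:ode}

From now on we fix an integer $D\ge3$, assume $s\ge D$, and put
\[
\ell=2D^2(D+1),\qquad m=\ell^2.
\]
Implied constants depend only on $D$. The parameter $\beta$ satisfies $\beta\ge(2s)^{\ell+1}$ and is large enough to absorb any of these constants. Further lower bounds on $\beta$ appear in Section~\ref{sect:linearize}.

Let $h$ be a nonzero real polynomial of degree at most $s$ and let $\xi\in\R$. Write
\[
h(z)=\sum_{k=0}^s a_k(z-\xi)^k,\qquad M(\rho)=\max_k|a_k|\rho^k\quad(\rho>0).
\]
The exponent $k$ is \emph{dominant} at $\rho$ if $|a_k|\rho^k=M(\rho)$, and \emph{significant} at $\rho$ if $|a_k|\rho^k>M(\rho)/\beta$. Note that $\ln M(\rho)$ is a convex function of $\ln\rho$, and that
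\begin{equation}\label{eqn:jets}
|h^{(p)}(z)|\le\beta M(\rho)\rho^{-p}\qquad\text{for $|z-\xi|=\rho$ and $0\le p<D$.}
\end{equation}

\begin{lemma}\label{lem:roots}
\emph{(a)} If some $k_0<D$ is dominant at $\rho$, then $h$ has fewer than $D$ roots in $[\xi-\rho/\beta,\xi+\rho/\beta]$.

\emph{(b)} Let $0<\rho_1\le\rho_2$. Suppose a set $S\subseteq\{0,\ldots,s\}$ with $|S|\le\ell$ contains every exponent that is significant at some $\rho\in[\rho_1,\rho_2]$. Then $h$ has fewer than $m$ roots in each of the intervals $\xi\pm[\rho_1,\rho_2]$.
\end{lemma}

\begin{proof}
(a) On this interval $|h^{(k_0)}(x)/k_0!-a_{k_0}|\le s^D|a_{k_0}|/\beta<|a_{k_0}|$. So $h^{(k_0)}$ has no root there, and Rolle's theorem applies.

(b) Each $k_0\in S$ is dominant on a subinterval of $[\rho_1,\rho_2]$, possibly empty, and these subintervals cover $[\rho_1,\rho_2]$. Fix $k_0$ and apply
\[
\prod_{k\in S\setminus\{k_0\}}\Big(\rho\frac{d}{d\rho}-k\Big)
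\]
to $h(\xi\pm\rho)$. The term with exponent $k_0$ is multiplied by a nonzero integer, and the other terms with exponents in $S$ disappear. The remaining terms total at most $(s+1)s^\ell M(\rho)/\beta<M(\rho)$. So the result has no zero where $k_0$ is dominant. By Rolle's theorem each factor of the operator loses at most one zero. Hence $h$ has fewer than $\ell$ roots on each of at most $\ell$ subintervals.
\end{proof}

\begin{definition}
A \emph{model equation} has the form
\begin{equation}\label{eqn:model}
\sum_{p=0}^{D-1}c_pe^{\mu_pt}\,h^{(p)}(\xi+e^t)=be^{\alpha t}+b'e^{\alpha't}.
\end{equation}
Here $c_p,b,b'\in\C$, some $c_p$ is nonzero, and $\mu_p,\alpha,\alpha'$ are real numbers of absolute value at most $2\beta$. The \emph{size} of term $p$ at radius $\rho$ is $|c_p|\rho^{\mu_p-p}$, and $W(\rho)$ denotes $M(\rho)$ times the largest size.

We say that $h$ \emph{nearly solves} (\ref{eqn:model}) at $\rho$ if the two sides differ by at most $\beta^{-7}W(\rho)$ whenever $\re t=\ln\rho$ and $|\im t|\le4$. The radius $\rho$ is \emph{clear} if any two nonzero terms with different values of $\mu_p-p$ have sizes that differ by a factor of at least $\beta^8$.
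\end{definition}

\begin{lemma}\label{lem:fewterms}
For each model equation there is a set $S$ of at most $D(D+1)$ exponents with the following property. If $h$ nearly solves the equation at a clear radius $\rho$, then every exponent significant at $\rho$ is in $S$. If $\alpha$, $\alpha'$, and all $\mu_p$ are zero, we may take $S=\{0,\ldots,D-1\}$.
\end{lemma}

\begin{proof}
Let $p^*$ be a term of largest size at $\rho$ and put $\nu=\mu_{p^*}-p^*$. With $(k)_p=k(k-1)\cdots(k-p+1)$ we have $h^{(p)}(\xi+e^t)=e^{-pt}\sum_k(k)_pa_ke^{kt}$. Divide (\ref{eqn:model}) by $c_{p^*}e^{\nu t}$. By (\ref{eqn:jets}) and clearness, each term with $\mu_p-p\ne\nu$ is then at most $\beta^{-7}M(\rho)$. Hence, for some constants $b_1,b_2$,
\[
\sum_k\Pi(k)a_ke^{kt}=b_1e^{(\alpha-\nu)t}+b_2e^{(\alpha'-\nu)t}+O(\beta^{-7}M(\rho)),
\qquad
\Pi(k)=\sum_{p:\,\mu_p-p=\nu}\frac{c_p}{c_{p^*}}(k)_p.
\]
Let $\delta=\beta^{-2}$ and let $\mathsf T$ be the shift $t\mapsto t+i\delta$. The operator $(\mathsf T-e^{i\delta(\alpha-\nu)})(\mathsf T-e^{i\delta(\alpha'-\nu)})$ annihilates the two exponentials on the right. Apply it, and take the $k$th Fourier coefficient over $-\pi\le\im t\le\pi$. Since $\delta|k-\alpha+\nu|\le1$, and likewise for $\alpha'$, we get
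\[
\beta^{-4}\,|k-\alpha+\nu|\,|k-\alpha'+\nu|\,|\Pi(k)|\cdot|a_k|\rho^k=O(\beta^{-7}M(\rho)).
\]
Call $k\in\{0,\ldots,s\}$ \emph{exceptional} for $p^*$ if it is at distance less than $1/2$ from $\alpha-\nu$ or $\alpha'-\nu$, or if $|\Pi(k)|<1/\beta$. Any other $k$ has $|a_k|\rho^k=O(\beta^{-2}M(\rho))$ and is not significant.

At most $D-1$ values of $k$ have $|\Pi(k)|<1/\beta$. Otherwise Lagrange interpolation would bound $|\Pi|$ by $Ds^{D-1}/\beta$ on $[0,s]$. Taking finite differences at $0$, the coefficient of $(k)_{p^*}$ in $\Pi$ would be at most $2^DDs^{D-1}/\beta<1$ in absolute value, but it equals $1$. So at most $D+1$ values are exceptional for $p^*$. They depend only on the equation and on $p^*$, and we let $S$ be their union over $p^*$.

In the special case, $\Pi(k)=(k)_{p^*}$ and $\alpha-\nu=\alpha'-\nu=p^*$, so the exceptional values are $0,\ldots,p^*$.
\end{proof}

\section{Linearizing a Hypersurface}\label{sect:linearize}

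Let $Q\in\R[y_0,\ldots,y_{D-1}]$ be a nonzero polynomial of degree at most $r$. The jet curve of a polynomial $f$ is
\[
\gamma_f(z)=\big(f(z),f'(z),\ldots,f^{(D-1)}(z)\big),\qquad z\in\C.
\]

\subsection{Sheets}

We define nonzero polynomials $Q_j\in\C[y_0,\ldots,y_j]$ downward from $Q_{D-1}=Q$. Given $Q_j$, let $\mathcal G$ be the set of its distinct irreducible factors that involve $y_j$. Let $Q_{j-1}$ be the product of
\begin{itemize}
\item the irreducible factors of $Q_j$ that do not involve $y_j$;
\item the leading coefficient and the discriminant, with respect to $y_j$, of $\prod_{G\in\mathcal G}G$;
\item the resultants $\operatorname{Res}_{y_j}(G,\partial G/\partial y_p)$, for $G\in\mathcal G$ and $p<j$ with $\partial G/\partial y_p\not\equiv0$.
\end{itemize}
None of these is zero. Each step at most squares the degree, up to a constant factor, so all degrees are $(2r)^{O(1)}$. The last polynomial $Q_{-1}$ is a nonzero constant. We regard all the $Q_j$ as functions on $\C^D$.

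Over the set where $Q_{j-1}\ne0$, the zero set of $Q_j$ is an unramified covering. Locally it is a disjoint union of graphs $y_j=\phi(y_0,\ldots,y_{j-1})$ of holomorphic functions. We call these the \emph{sheets of level $j$}. For a sheet put
\[
u=y_j-\phi(y_0,\ldots,y_{j-1}),\qquad u_p=\partial u/\partial y_p.
\]
Thus $u_j=1$ and $u_p=0$ for $p>j$. For $p<j$, $u_p$ is the value of $(\partial G/\partial y_p)/(\partial G/\partial y_j)$ on the sheet. Because of the resultants, it is either identically zero or nowhere zero.

A polynomial $f$ of degree at most $s$ is \emph{degenerate} if $\prod_jQ_j(\gamma_f(z))$ vanishes identically. Otherwise the complex zeros of this product are the \emph{special points} of $f$. Away from them every sheet can be continued analytically along $\gamma_f$. The \emph{test functions} of $f$ are the functions $u\circ\gamma_f$, together with those $u_p\circ\gamma_f$ that are not identically zero. They may be multivalued, and they have no zeros away from the special points.

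We fix $\beta=(rs)^{O(1)}$ so that it also bounds the total number of sheets and the number of special points of each $f$, and so that the next lemma holds. We then put
\[
R=\beta^{100D^3},\qquad L=R^{\beta}.
\]
Thus $R$ and $\log L$ are both $(rs)^{O(1)}$.

\begin{lemma}\label{lem:bloch}
Let $\Gamma:\C\to\C^D$ be a polynomial map of degree at most $s$. Suppose $Q_{j-1}\circ\Gamma$ has no zero in the disc $|z-z_0|<\varrho$. For a sheet of level $j$, let $\psi$ be $u\circ\Gamma$ or $u_p\circ\Gamma$, and suppose $\psi$ has no zero in the disc. Then $|\psi'(z_0)/\psi(z_0)|\le\beta/\varrho$. Consequently,
\[
\psi(z)/\psi(z_0)=1+O(\beta|z-z_0|/\varrho)\qquad\text{for }|z-z_0|\le\varrho/\beta.
\]
\end{lemma}

\begin{proof}
Over the disc the sheet is an open part of the plane curve $G(\Gamma_0(z),\ldots,\Gamma_{j-1}(z),y)=0$, and $\psi$ is the restriction of a rational function of $(z,y)$. All degrees are $(rs)^{O(1)}$. By B\'ezout's theorem, $\psi$ is constant or takes each value at most $v=(rs)^{O(1)}$ times. In the latter case the image of $\log\psi$ contains no disc of radius greater than $\pi v$, since such a disc contains $v+1$ points that are congruent modulo $2\pi i$.

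Bloch's theorem~\cite[Ch.~XII]{Conway} says that the image of a disc of radius $\varrho$ about $z_0$ under a holomorphic function $F$ contains a disc of radius $\Omega(\varrho|F'(z_0)|)$. Taking $F=\log\psi$ gives $|\psi'(z_0)/\psi(z_0)|=O(v/\varrho)$. The last assertion follows by applying this bound at nearby centers and integrating.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $K\ge\beta K'>0$, and suppose $Q_{j-1}(y+w)\ne0$ whenever $|w_p|\le K\varrho_p$ for all $p$. If $|w_p|\le K'\varrho_p$ for all $p$, then every sheet of level $j$ satisfies
\[
u(y+w)-u(y)=\sum_pu_p(y)w_p+O\Big(\frac{\beta K'}{K}\sum_p|u_p(y)w_p|\Big).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bloch} to each nonzero $u_p$, with $\Gamma(z)=y+zw$ and $\varrho=K/K'$. Then integrate $\sum_pu_p(y+zw)w_p$ over $0\le z\le1$.
\end{proof}

\subsection{Rings}

A \emph{ring} is a set $\{z:\rho_1\le|z-\xi|\le\rho_2\}$ with $\xi\in\R$ and $0<\rho_1\le\rho_2<\infty$. We parametrize it by $z=\xi+e^t$, with $t$ in the rectangle
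\[
\Omega=\{t:\ \ln\rho_1\le\re t\le\ln\rho_2,\ |\im t|\le4\}.
\]
A nondegenerate $f$ is \emph{regular} on the ring if two conditions hold. First, the ring contains no special point of $f$. Second, each test function $\psi$, continued over $\Omega$, has a \emph{model} $ce^{\mu t}$, with $\mu$ real and $|\mu|\le2\beta$, such that
\[
\big|\psi(\xi+e^t)/(ce^{\mu t})-1\big|\le R^{-1/3}\qquad\text{on }\Omega.
\]

\begin{lemma}\label{lem:models}
\emph{(a)} If $f$ has no special point within distance $\sqrt R\rho_2$ of $\xi$, then $f$ is regular on the ring, and all its models may be taken constant.

\emph{(b)} Suppose $f$ has no special point with $\rho_-<|z-\xi|<\rho_+$, where $0\le\rho_-<\rho_+\le\infty$ and $\rho_+\ge L^2\rho_-$. Continue the sheets over the strip $\rho_-<|e^t|<\rho_+$. Then each test function satisfies
\[
\psi(\xi+e^t)=\big(1+O(\beta^2/R)\big)ce^{\mu t}\qquad\text{for }L\rho_-\le|e^t|\le\rho_+/L,
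\]
for some $c\ne0$ and some real $\mu$ with $|\mu|\le2\beta$. The exponents $\mu$ that belong to one sheet are integer multiples of $1/q$, for some integer $q\le\beta$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:bloch}. For (b), the sheet returns to itself after $q\le\beta$ turns around $\xi$. So $\Psi(t)=\psi(\xi+e^t)$ has period $2\pi iq$, and we can write
\[
\Psi'(t)/\Psi(t)=\sum_{l\in\mathbb Z}\kappa_le^{lt/q}.
\]
Here $\mu=\kappa_0$ is a winding number divided by $q$. When $e\rho_-\le|e^t|\le\rho_+/e$, Lemma~\ref{lem:bloch} with $\varrho=|e^t|/2$ gives $|\Psi'/\Psi|\le2\beta$. Hence $|\mu|\le2\beta$. On the stated range Cauchy's estimates give
\[
|\kappa_le^{lt/q}|\le2\beta(e/L)^{|l|/q}\le2\beta(e/R)^{|l|}.
\]
Integrating term by term, $\log\Psi(t)=\log c+\mu t+O(\beta^2/R)$.
\end{proof}

We can now produce the differential equations. Although there may be many sheets, two from each level are enough for the whole ring.

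\begin{lemma}\label{lem:ring}
Let $f\ne g$ be regular on a ring, with chosen models. Suppose that for each $\rho\in[\rho_1,\rho_2]$ there is a real $x$ with $|x-\xi|=\rho$ such that $Q$ vanishes somewhere on the segment from $\gamma_f(x)$ to $\gamma_g(x)$. Then there are at most $2D$ model equations such that, at every $\rho\in[\rho_1,\rho_2]$, $h=g-f$ nearly solves one of them.

In each equation the coefficients $c_pe^{\mu_pt}$ are the models of the functions $u_p\circ\gamma_f$ for one sheet, and $\alpha,\alpha'$ are exponents of models of $f$ and $g$.
\end{lemma}

\begin{proof}
Put $K_j=\beta^{2(D-j)+8}$. For $z=\xi+e^t$ with $t\in\Omega$ and $|e^t|=\rho$, let $P(z,K)$ be the closed polydisc with center $\gamma_f(z)$ and radii $KM(\rho)\rho^{-p}$, $0\le p<D$. By (\ref{eqn:jets}), $\gamma_g(z)\in P(z,\beta)$.

Take a sheet of level $j$, continued along $\gamma_f$ over $\Omega$. Let $be^{\alpha t}$ be the model of $u\circ\gamma_f$. Let $c_pe^{\mu_pt}$ be the model of $u_p\circ\gamma_f$, with $c_p=\mu_p=0$ if that function is zero. As before, $W(\rho)=M(\rho)\max_p|c_p|\rho^{\mu_p-p}$. Call the sheet \emph{far} at $\rho$ if
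\[
|b|\rho^\alpha\ge\beta K_jW(\rho).
\]
Since $\ln W$ is convex in $\ln\rho$, these radii form an interval, possibly empty. Let $\mathcal R_j$ be the set of $\rho\in[\rho_1,\rho_2]$ at which all sheets of level at most $j$ are far. Then $[\rho_1,\rho_2]=\mathcal R_{-1}\supseteq\mathcal R_0\supseteq\cdots$ are intervals.

We claim that if $\rho\in\mathcal R_j$, then $Q_j$ has no zero in $P(z,K_j)$. This is trivial for $j=-1$. For $j\ge0$, by induction $Q_{j-1}$ has no zero in $P(z,K_{j-1})$. By Lemma~\ref{lem:linear}, for each sheet of level $j$ the function $u$ varies by $O(K_jW)$ on $P(z,K_j)$. Its absolute value at the center is at least $\beta K_jW/2$. So no sheet meets $P(z,K_j)$, which proves the claim. Since $K_{D-1}\ge\beta$, the claim and the hypothesis on $Q$ show that $\mathcal R_{D-1}$ is empty.

Thus every $\rho$ lies in $\mathcal R_{j-1}\setminus\mathcal R_j$ for some $0\le j<D$. The intersection of finitely many intervals is the intersection of at most two of them. So for each $j$ we can select at most two sheets of level $j$ such that, at each radius of $\mathcal R_{j-1}\setminus\mathcal R_j$, one of them is not far.

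Fix a selected sheet. For $\rho\in\mathcal R_{j-1}$ it extends over $P(z,K_{j-1})$, and in particular along the segment from $\gamma_f(z)$ to $\gamma_g(z)$. The result depends continuously on $t$, and $\{t\in\Omega:|e^t|\in\mathcal R_{j-1}\}$ is connected. So on this set $u(\gamma_g(z))$ agrees with a \emph{single} test function of $g$. Let $b'e^{\alpha't}$ be its model. Lemma~\ref{lem:linear}, with $K'=\beta$ and $K=K_{j-1}\ge\beta^{12}$, gives
\[
\sum_pu_p(\gamma_f(z))\,h^{(p)}(z)=u(\gamma_g(z))-u(\gamma_f(z))+O(\beta^{-9}W).
\]
Each term on the left is $O(\beta W)$. If the sheet is not far at $\rho$, then $u(\gamma_f(z))=O(\beta K_0W)$, and hence also $u(\gamma_g(z))=O(\beta K_0W)$. Replacing every test function by its model therefore adds an error of $O(R^{-1/3}\beta K_0W)=O(\beta^{-9}W)$. So at $\rho$, $h$ nearly solves
\[
\sum_pc_pe^{\mu_pt}h^{(p)}(\xi+e^t)=b'e^{\alpha't}-be^{\alpha t}.\qedhere
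\]
\end{proof}

\section{Polynomials with Separated Jets}\label{sect:separation}

Keep $Q$ fixed, and consider at most $n$ nondegenerate real polynomials of degree at most $s$. Let $Z$ be the set of all their special points. There are infinitely many scales around a special point, and we cannot afford to cut at all of them. We single out a few.

Let $z$ be a special point of $f$ and let $\xi=\re z$. The \emph{marked radii} of $(f,z)$ are the positive numbers among the following.
\begin{itemize}
\item[(M1)] The distances from $\xi$ to the special points of $f$.
\item[(M2)] For each maximal annulus about $\xi$ to which Lemma~\ref{lem:models}(b) applies, and each sheet over it, consider the models $c_pe^{\mu_pt}$ of the nonzero $u_p\circ\gamma_f$. For each pair with $\mu_p-p\ne\mu_{p'}-p'$, take the $\rho$ at which $|c_p|\rho^{\mu_p-p}=|c_{p'}|\rho^{\mu_{p'}-p'}$.
\item[(M3)] For each integer $k\ge0$ with $2^k\le|Z|$, the least radius of a closed disc about $z$ that contains at least $2^k$ points of $Z$.
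\end{itemize}
The purpose of (M3) is to let two different polynomials use a common center. It has the following property.
\begin{quote}
If $z\ne z'$ are in $Z$ and $\delta=|z-z'|$, then one of them has a radius of type (M3) in $[\delta/3,3\delta]$.
\end{quote}
Indeed, the discs of radius $\delta/3$ about $z$ and $z'$ are disjoint. Say the first contains no more points of $Z$ than the second. The disc of radius $3\delta$ about $z$ contains both, so it has at least twice as many points as the first. The count therefore passes a power of $2$ between the radii $\delta/3$ and $3\delta$.

The \emph{cut points} of $f$ are the following, for each of its special points $z$. We take $\xi=\re z$ itself. For each marked radius $\delta$ of $(f,z)$ we also take the points
\[
\xi\pm\delta(1+R^{-3})^k,\qquad k\in\mathbb Z,\quad L^{-3}\le(1+R^{-3})^k\le L^3.
\]
There are $O(\beta^2+\log n)$ marked radii for each $z$, and each gives $O(R^3\log L)$ points. So $f$ has $(rs)^{O(1)}\log(2n)$ cut points. They include all its real special points.

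Let $I$ be a compact interval with no cut point of $f$, and let $\delta$ be a marked radius of $(f,z)$. By the spacing of the cut points,
\begin{equation}\label{eqn:short}
|I|\le R^{-3}\max\{|x-\xi|,\ \delta/L^2\}\qquad\text{whenever $x\in I$ and $|x-\xi|\le L^2\delta$.}
\end{equation}
Let $[\rho_1,\rho_2]$ be the range of $|x-\xi|$ on $I$. Applying (\ref{eqn:short}) at the point of $I$ nearest to $\xi$ shows that
\begin{equation}\label{eqn:long}
|I|>R^{-3}\rho_2\quad\Longrightarrow\quad\text{$(f,z)$ has no marked radius in $[\rho_1/L^2,\ L^2\rho_2]$.}
\end{equation}

\begin{theorem}\label{thm:separation}
Let $f$ and $g$ be two of the polynomials, and let $I$ be a compact interval that contains no cut point of either. Suppose that for some $x\in I$ the points $\gamma_f(x)$ and $\gamma_g(x)$ lie in different connected components of $\{Q\ne0\}\subseteq\R^D$. Then $h=g-f$ has fewer than $m$ roots in $I$.
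\end{theorem}

\begin{proof}
We may assume $|I|>0$. On any real interval that contains $I$ and no special point of $f$ or $g$, the two jet curves stay in their components. At every point of such an interval, the segment joining them meets $\{Q=0\}$. This supplies the hypothesis on $Q$ in both applications of Lemma~\ref{lem:ring} below.

\medskip
\noindent\emph{Case 1: every special point of $f$ and $g$ is at distance at least $R|I|$ from $I$.}
Take any $\xi\in I$, and put $\rho_1=\beta|I|$ and $\rho_2=\sqrt R|I|/2$. By Lemma~\ref{lem:models}(a), both polynomials are regular on this ring, with constant models. Lemma~\ref{lem:ring} gives at most $2D$ equations in which all exponents are zero.

In each equation, each of the at most $D^2$ pairs of terms prevents clearness only on an interval of radii whose endpoints have ratio at most $\beta^{16}$. Since $\rho_2/\rho_1>\beta^{32D^3}$, some $\rho\in[\rho_1,\rho_2]$ is clear for all the equations. By Lemma~\ref{lem:fewterms}, a dominant exponent at $\rho$ is less than $D$. Since $|I|\le\rho/\beta$, Lemma~\ref{lem:roots}(a) shows that $h$ has fewer than $D$ roots in $I$.

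\medskip
\noindent\emph{Case 2: some special point $z$ is at distance less than $R|I|$ from $I$.}
By symmetry assume that $z$ belongs to $f$. Let $\xi=\re z$, which is not in $I$, and let $[\rho_1,\rho_2]$ be the range of $|x-\xi|$ on $I$. Then $0<\rho_1<R|I|$ and $\rho_2=\rho_1+|I|$, so
\begin{equation}\label{eqn:notshort}
|I|>\rho_2/(2R).
\end{equation}
By (\ref{eqn:long}), $(f,z)$ has no marked radius in $[\rho_1/L^2,L^2\rho_2]$. This has three consequences.
\begin{itemize}
\item By (M1), $f$ is regular on the ring given by $\xi,\rho_1,\rho_2$. We use the models that Lemma~\ref{lem:models}(b) gives for the maximal annulus.
\item By (M2), every $\rho\in[\rho_1,\rho_2]$ is clear for every equation whose left side comes from a sheet along $\gamma_f$. Indeed, two terms with different $\mu_p-p$ have sizes differing by a factor of at least $L^{2/q}\ge R^2$.
\item The distance $|z-\xi|$ is zero or marked, and it is less than $R|I|\le R\rho_2$. Hence $|z-\xi|<\rho_1/L^2$.
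\end{itemize}

We next show that $g$ is regular on the same ring. Suppose first that $g$ has a special point $z'$ with $\rho_1/R\le|z'-\xi|\le R\rho_2$, and put $\xi'=\re z'$. Then $\delta=|z-z'|$ lies in $[\rho_1/(2R),2R\rho_2]$, so $(f,z)$ has no marked radius in $[\delta/3,3\delta]$. By the property of (M3), $(g,z')$ has one, say $\delta'$. The point $x\in I$ nearest to $\xi$ satisfies $|x-\xi'|\le\rho_1+\delta\le L^2\delta'$. Now (\ref{eqn:short}), applied to $(g,z')$, gives
\[
|I|\le R^{-3}(\rho_1+\delta)\le3\rho_2/R^2.
\]
This contradicts (\ref{eqn:notshort}), so there is no such $z'$.

If $g$ has no special point within distance $R\rho_2$ of $\xi$, it is regular by Lemma~\ref{lem:models}(a). Otherwise it has a special point $z'$ with $|z'-\xi|<\rho_1/R$. Put $\xi'=\re z'$. Distances from $\xi'$ to points of the ring agree with distances from $\xi$ up to a factor $1\pm1/R$. By (\ref{eqn:notshort}) and (\ref{eqn:long}), applied to $(g,z')$, the estimate of Lemma~\ref{lem:models}(b) for $g$ with center $\xi'$ holds on the whole ring. For $t\in\Omega$ we can write $\xi+e^t=\xi'+e^{t'}$ with $t'=t+O(1/R)$. Then $e^{\mu t'}=(1+O(\beta/R))e^{\mu t}$, so $g$ is regular in this case too.

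By Lemmas~\ref{lem:ring} and~\ref{lem:fewterms}, at most $2D\cdot D(D+1)=\ell$ exponents of $h$ are significant anywhere in $[\rho_1,\rho_2]$. Lemma~\ref{lem:roots}(b) shows that $h$ has fewer than $m$ roots in $I$.
\end{proof}

\section{Counting Lenses}\label{sect:counting}

We use the polynomial partitioning theorem in the following form.

\begin{theorem}[Guth and Katz~\cite{GK15}]\label{thm:GK}
There is a constant $c=c(D)\ge1$ with the following property. For every finite $X\subset\R^D$ and every integer $r\ge1$, there is a nonzero real polynomial $Q$ of degree at most $r$ such that each connected component of $\{Q\ne0\}$ contains at most $c|X|/r^D$ points of $X$.
\end{theorem}

Put $r=\ceil{4cs}$. Let $\tau(n)$ be the maximum of $T_m(s,n')/n'$ over positive integers $n'\le n$, with $\tau(n)=0$ for $n<2$. We derive a recurrence for $\tau$.

Take $T$ pairwise non-overlapping $m$-lenses among $f_1,\ldots,f_n$. Enlarge their intervals slightly, keeping them non-overlapping. The lenses then survive any small enough perturbation of the coefficients. So we may assume that all $n(s+1)$ coefficients are algebraically independent over $\mathbb Q$. For each lens $(a,b,I)$ choose a rational $x\in I$, and represent the lens by the point $\gamma_{f_a}(x)$. These $T$ points are distinct. Apply Theorem~\ref{thm:GK} to them, and call the components of $\{Q\ne0\}$ \emph{cells}. We discard two kinds of lenses.

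First, we discard the lenses that involve a degenerate polynomial. If $f_a$ is degenerate, then the nonzero polynomial $\prod_jQ_j$ vanishes at $\gamma_{f_a}(0)$. Its degree $d$ is $s^{O(1)}$. The points $\gamma_{f_a}(0)$ have algebraically independent coordinates, because $s\ge D$. So no nonzero polynomial of degree $d$ vanishes at $\binom{d+D}{D}$ of them. There are thus $s^{O(1)}$ degenerate polynomials, each in at most $ns$ lenses.

Second, we discard the lenses whose interval contains a cut point of one of their two polynomials, as defined in Section~\ref{sect:separation}. The lenses do not overlap, so each cut point of each polynomial accounts for at most one lens. In all we have discarded at most $nF$ lenses, where $F=s^{O(1)}\log(2n)$.

By Theorem~\ref{thm:separation}, for each remaining lens $(a,b,I)$ the curves $\gamma_{f_a}$ and $\gamma_{f_b}$ lie in the \emph{same} cell over $I$. This is the cell that contains the representative point.

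A nondegenerate jet curve meets $\{Q=0\}$ for at most $rs$ real values of $x$, so it visits at most $2rs$ cells. Call a cell \emph{crowded} if more than $n/r^{D-2}$ nondegenerate curves visit it. There are at most $2sr^{D-1}$ crowded cells. Together they contain at most
\[
2sr^{D-1}\cdot cT/r^D\le T/2
\]
representative points. An uncrowded cell visited by $n'$ nondegenerate curves contains at most $n'\tau(n/r^{D-2})$ of the remaining lenses. The numbers $n'$ sum to at most $2rsn$. Hence
\[
T\le nF+T/2+2rsn\cdot\tau(n/r^{D-2}).
\]
The same argument applies to every smaller number of polynomials, and $4rs\le r^2$. So
\[
\tau(n)\le r^2\,\tau(n/r^{D-2})+2F.
\]
Unrolling the recurrence gives $\tau(n)\le4Fn^{2/(D-2)}$, that is,
\begin{equation}\label{eqn:lenses}
T_m(s,n)\le s^{O(1)}\,n^{1+2/(D-2)}\log(2n).
\end{equation}

\begin{theorem}\label{thm:cutting}
For every $\eps\in(0,1)$ there are constants $C$ and $m=O(\eps^{-6})$ such that the following holds for all $n\ge1$ and $s\ge2$. The graphs of any $n$ distinct real polynomials of degree at most $s$ can be cut into at most $s^Cn^{1+\eps}$ arcs, any two of which meet at most $m$ times.
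\end{theorem}

\begin{proof}
Take $D=\ceil{4/\eps}+2$, so that $m=\ell^2=O(\eps^{-6})$. If $s<D$, replace $s$ by $D$. Combine (\ref{eqn:lenses}) with Lemma~\ref{lem:reduction}, and absorb constant factors into $s^C$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C$ such that, for all $n,s\ge2$,
\[
n\floor{s/2}\le E(s,n)\le s^Cn^{1+\eps}.
\]
In particular, $E(s,n)=n^{1+o(1)}$ if and only if $s=n^{o(1)}$.
\end{theorem}

\begin{proof}
The lower bound is Theorem~\ref{thm:lower}. For the upper bound we may assume $\eps<1$. By Lemma~\ref{lem:reduction} and (\ref{eqn:lenses}), $E(s,n)\le\lambda(m+2,N)$, where $N\le s^{C'}n^{1+\eps/2}$ and $m,C'$ depend only on $\eps$. Now apply Theorem~\ref{thm:fixed}.
\end{proof}

Applying Theorem~\ref{thm:main} with $\eps/2$ shows that $E(\ceil{n^\delta},n)=O(n^{1+\eps})$ for all small enough $\delta$. Together with Theorem~\ref{thm:WP}, this is the separation announced in the introduction.

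\section{Conclusion and Open Problems}\label{sect:conclusion}

The envelope of $n$ polynomials stays nearly linear in $n$ for exactly as long as the degree is $n^{o(1)}$. In particular, there is an absolute constant $c_0>0$ such that, for large $n$, an envelope with at least $n^2$ pieces needs degree at least $n^{c_0}$. By Theorem~\ref{thm:WP}, Davenport-Schinzel sequences of that length exist at order $n^\delta$ for every $\delta>0$. The upper bound also holds for trigonometric polynomials of degree $s$ over one period, by the substitution $x=\tan(\theta/2)$. We leave the following questions open.

\begin{itemize}
\item Is $E(s,n)=(ns)^{1+o(1)}$ for \emph{all} $s$? This would match Theorem~\ref{thm:lower}. Our argument loses a factor of $s$ in each round of partitioning, and larger powers of $s$ in the choice of cut points.

\item How many cuts are needed to make the arcs pairwise meet at most $m$ times? Theorem~\ref{thm:cutting} gives the exponent $1+O(m^{-1/6})$ in $n$. The exponent $3/2$ of Sharir and Zahl for $m=1$ suggests that $1+O(1/m)$ may be attainable.

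\item Does Theorem~\ref{thm:main} hold for the solutions of an arbitrary linear equation of order $s+1$ with constant coefficients and real characteristic roots? If the roots are $0,1,\ldots,s$ it does, by the substitution $x=e^t$. For general roots our proof breaks down, because $Q\circ\gamma_f$ can be a sum of exponentially many exponentials.
\end{itemize}

\end{document}
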